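\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\msh}{\mu\mathsf{sh}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\shl}{\mathcal{L}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\shom}{\mathcal{H}om}
\newcommand{\ms}{\operatorname{ss}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DD}{\mathrm{D}'}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Wandering Legendrians and ends of manifolds]
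{Quantization of wandering Legendrian submanifolds and ends of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a closed connected Legendrian submanifold of the cosphere bundle of an arbitrary manifold $N$. Suppose that, for some contact form, the Reeb trajectories leaving $\Lambda$ exist for all positive times and never come back, and that a positive isotopy pushes $\Lambda$ to infinity. We construct a canonical sheaf on $N$ with microsupport $\Lambda$ and deduce that $\Lambda$ has the homotopy type of an end of $N$. If $\dim N\geq 6$, this end has a collar whose boundary is simple homotopy equivalent to $\Lambda$. Conversely, every collar gives such a Legendrian. Guillermou's theorem on exact Lagrangians of $T^*M$ is the case of the translation flow on $M\times\R$. It follows that his theorem holds for every complete contact form on $J^1M$.
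\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ be a connected manifold of dimension $n\geq2$ and let $\pi\colon S^*N\to N$ be its cosphere bundle. When $N=M\times\R$, with coordinates $(t;\tau)$ on $T^*\R$, the open set $\{\tau>0\}$ of $S^*N$ is the jet space $J^1M$, and its standard Reeb flow is the translation in $t$. A closed connected exact Lagrangian of $T^*M$ lifts to a Legendrian $\Lambda\subset J^1M$ without chords for this flow. The main theorem of Guillermou's paper~\cite{G12} gives a unique sheaf with microsupport $\Lambda$ which is $0$ for $t\ll0$ and constant of rank one for $t\gg0$. It implies that $\Lambda\to M$ is a homotopy equivalence, a result first obtained by Abouzaid and Kragh~\cite{A12,Kr13} after work of Fukaya--Seidel--Smith and Nadler~\cite{FSS08,N09}.

Since then the equivalence has been shown to be simple~\cite{AK18}. There are constraints on the stable Gauss map~\cite{J20,ACGK20} and on the normal invariant~\cite{AACK25,PS25}, and a counterexample to the nearby Lagrangian conjecture has been announced~\cite{O26}. The construction of the sheaf has been extended to several classes of noncompact or nonexact Lagrangians~\cite{JT17,Li23,IK23}. The topological results just quoted all keep the original setting: the product $M\times\R$, the half space $\{\tau>0\}$ and the translation flow.

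Here we remove these three restrictions. Let $\Omega\subset S^*N$ be any open set and $\Lambda\subset\Omega$ a closed (compact, nonempty, without boundary) Legendrian submanifold. Contact forms are assumed to define the standard cooriented contact structure. We consider two conditions.
\begin{itemize}
\item[(W)] $\Lambda$ is \emph{wandering}: for some contact form on $\Omega$, the Reeb trajectories starting on $\Lambda$ exist for all positive times and never return to $\Lambda$.
\item[(E)] $\Lambda$ \emph{escapes}: there is a positive Legendrian isotopy $(\Lambda_s)_{s\geq0}$ in $\Omega$, with $\Lambda_0=\Lambda$, such that the front $\pi(\Lambda_s)$ eventually leaves every compact subset of $N$.
\end{itemize}
The isotopy in (E) need not be related to the flow in (W), and the $\Lambda_s$ may meet each other. In~\cite{G12} the translation flow gives both conditions. For $\Lambda$ connected and satisfying (W) and (E) we prove the following.
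\begin{enumerate}
\item The fronts $\pi(\Lambda_s)$ converge to an isolated end $\e$ of $N$. The Maslov class of $\Lambda$ vanishes, and there is a canonical simple sheaf with microsupport $\Lambda$ which is constant of rank one near $\e$ (Theorem~\ref{thm:quant}).
\item The projection is a homotopy equivalence between $\Lambda$ and the end $\e$ (Theorem~\ref{thm:homotopy}).
\item If $n\geq6$, then $\e$ has a collar $M\times[0,\infty)$, with $M$ a closed manifold, for which $\Lambda\to M$ is a simple homotopy equivalence (Theorem~\ref{thm:collar}).
\end{enumerate}
Nothing is assumed on the topology of $N$: the product structure at infinity is now part of the conclusion. The converse of (3) is easy. Hence, in dimension at least $6$, \emph{an end has a collar if and only if some wandering Legendrian escapes to it}. In (3) the collar cannot be prescribed, even for $N=M\times\R$. In particular there are Legendrians satisfying (W) and (E) which are not isotopic to any of those of~\cite{G12} (Example~\ref{ex:milnor}).

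\subsection*{Reeb chords}
For $\Omega=J^1M$ condition (E) always holds. We obtain that \emph{a closed Legendrian of $J^1M$ whose projection to $M$ is not a homotopy equivalence has a Reeb chord for every contact form with complete Reeb flow} (Corollary~\ref{cor:jet}). No other condition at infinity is needed, and the flow may have trapped orbits. This gives Arnold's chord conjecture for simply connected Legendrians in the cosphere bundle of a closed manifold covered by $\R^n$ (Corollary~\ref{cor:chord}). Other cases of the conjecture are treated in~\cite{Mo01,BC26}.

We do not know whether (W) alone, with $\Omega=S^*N$, forces $\Lambda$ to have the homotopy type of an end. For closed $N$ this would be the full chord conjecture in $S^*N$, which we do not prove. We also add nothing to the known constraints on embedded exact Lagrangians of $T^*M$; what is enlarged is the range of the theorem.

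\subsection*{Quantization}
We start from the doubling construction of~\cite{G12}, in the form given by Nadler--Shende and Kuo--Li~\cite{NS20,KL22}. It produces a sheaf whose microsupport consists of $\Lambda$ and a nearby copy. In~\cite{G12} the copy is translated to infinity. Our Reeb flow may keep it in a compact set, and the isotopy of (E) may drag it through $\Lambda$. We therefore use the two motions for different purposes. By Kuo's wrapping formula~\cite{Ku23}, the Reeb flow shows that the left adjoint of the microlocalization functor is fully faithful. The isotopy of (E) controls the supports of its values. Comparing the two motions shows that these sheaves are determined by their germs at infinity. The comparison is modelled on the cofinality arguments of Ganatra--Pardon--Shende~\cite{GPS20}.

\subsection*{Topological consequences}
As in~\cite{A12,G12} we take tensor products with local systems of infinite rank. A nilpotence argument, familiar in descent theory~\cite{Ma16}, gives a sheaf with constant germ of rank one before anything is known about the Maslov class. This replaces the orbit categories of~\cite{G12} and requires no tameness of the end. The constructibility of this sheaf then kills Siebenmann's obstruction to a collar, and Verdier duality computes the Whitehead torsion.

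\part{Quantization of wandering Legendrians}

\section{Microlocal theory of sheaves}\label{sec:recall}

Let $\cor$ be a commutative ring. We write $\Sh(N)$ for the stable $\infty$-category of sheaves of unbounded complexes of $\cor$-modules. All functors are derived and $\Hom$ denotes the complex of morphisms. We refer to~\cite{KS90} for the microsupport, and to~\cite{RS18,JT17,NS20} for the unbounded setting. We let $\ms(F)\subset S^*N$ be the image of the microsupport of $F$ with the zero section removed. For a closed set $A\subset S^*N$, the subcategory $\Sh_A(N)$ of the $F$ with $\ms(F)\subset A$ is stable under limits and colimits. The objects of $\Loc(N)=\Sh_\emptyset(N)$ are called local systems.

\subsection*{The Kashiwara--Schapira stack}
For a closed Legendrian $\Lambda$ we let $\msh(\Lambda)$ be the category of global objects of its Kashiwara--Schapira stack. For $A$ closed and disjoint from $\Lambda$ we have the microlocalization functor
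$$m\colon\Sh_{\Lambda\cup A}(N)\to\msh(\Lambda).$$
It satisfies $\Hom(mF,mG)\simeq\Gamma(\Lambda;\mu hom(F,G))$ and commutes with the tensor product by local systems. On $\Sh_\Lambda(N)$ it commutes with products and its kernel is $\Loc(N)$; see~\cite{NS20,KL22}.

The objects of $\msh(\Lambda)$ are local systems on $\Lambda$ twisted by the Maslov class $\mu\in H^1(\Lambda;\Z)$ and a relative Stiefel--Whitney class~\cite{G12,G23,J20}. Their stalks are defined up to shift, and an object is \emph{simple} if its stalks are shifts of $\cor$. A sheaf $F$ is called simple if $mF$ is. We use the following consequences of this description.
\begin{itemize}
\item[(a)] Transport along a loop $\gamma$ identifies a stalk $V$ with $V[\mu(\gamma)]$.
\item[(b)] Over $\F_2$ there is always a nonzero object, with stalk $\bigoplus_{i\in\Z}\F_2[i]$, and there is a simple one if $\mu=0$.
\item[(c)] Over $\Z$, hence over any ring, there is a simple object if $\mu=0$ and $w_i(\Lambda)=\pi^*w_i(N)$ for $i=1,2$.
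\item[(d)] If $E$ is simple, then $\shl\mapsto E\otimes\shl$ is an equivalence from $\Loc(\Lambda)$ to $\msh(\Lambda)$.
\end{itemize}

\subsection*{Contact isotopies}
By a \emph{Hamiltonian} we mean a smooth function $H$ on $T^*N\setminus N$, homogeneous of degree one, whose support in $S^*N$ is compact. Its flow on $S^*N$ is $\varphi^H_t$. By~\cite{GKS12} it defines an autoequivalence $\Phi^H$ of $\Sh(N)$, with $\ms(\Phi^HF)=\varphi_1^H(\ms F)$, which preserves simple sheaves.

For $H\leq H'$ there are continuation morphisms $\Phi^H\to\Phi^{H'}$, compatible with composition~\cite{GKS12,Ku23}. They are microlocal isomorphisms outside $S=\supp H\cup\supp H'$, and isomorphisms of sheaves outside $\pi(S)$. If $H\geq0$ and $\ms(G)\cap\supp H=\emptyset$, then $G\to\Phi^HG$ is an isomorphism. In this case naturality shows that, for all $F$, continuation induces
\begin{equation}\label{eq:inert}
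\Hom(\Phi^HF,G)\xrightarrow{\ \sim\ }\Hom(F,G).
\end{equation}

The first part of the next statement is a form of the microlocal Morse lemma, already used in~\cite{G12} for translations. The second is Kuo's wrapping formula.

\begin{proposition}[see~\cite{Ku23,KL22}]\label{prop:wrap}
{\rm(i)} Let $H\geq0$ be a Hamiltonian and suppose that $\ms(F)\cap\varphi_t^H(\ms G)=\emptyset$ for $0<t\leq1$. Then $\Hom(F,G)\to\Hom(F,\Phi^HG)$ is an isomorphism.

{\rm(ii)} Let $A\subset S^*N$ be closed. Let $0\leq H_1\leq H_2\leq\cdots$ be Hamiltonians supported outside $A$, such that any Hamiltonian supported outside $A$ is bounded above by some $H_i$. Then $F\mapsto\varinjlim_i\Phi^{H_i}F$ is left adjoint to the inclusion $\Sh_A(N)\subset\Sh(N)$.
\end{proposition}

\subsection*{Doubling}
Given a Reeb flow defined near $\Lambda$, we write $\Lambda^t$ for the image of $\Lambda$ at time $t$, and $\Lambda^I=\bigcup_{t\in I}\Lambda^t$.

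\begin{theorem}[\cite{G12,NS20}, {\cite[\S4]{KL22}}]\label{thm:double}
For $\delta>0$ small enough there is a fully faithful functor $w\colon\msh(\Lambda)\to\Sh_{\Lambda^{-\delta}\cup\Lambda^\delta}(N)$ with the following property. Let $\Lambda'$ be a compact Legendrian, possibly empty, disjoint from $\Lambda^{[-\delta,\delta]}$. Then, naturally in $E\in\msh(\Lambda)$ and $G\in\Sh_{\Lambda\cup\Lambda'}(N)$,
\begin{align}
\Hom(wE,G)&\simeq\Hom(E,mG),\label{eq:left}\\
\Hom(G,wE[1])&\simeq\Hom(mG,E).\label{eq:right}
\end{align}
\end{theorem}

In~\cite{KL22} the Legendrians are subanalytic. A smooth one becomes real analytic after a small contact isotopy~\cite[Cor.~6.25]{CE12}. To include $\Lambda'$, one doubles $\Lambda\cup\Lambda'$ with a smaller width and extends $E$ by zero. One then returns to the width $\delta$ by a contact isotopy supported away from $\Lambda\cup\Lambda'$, which does not change $G$.

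\section{Deformation of the microsupport}\label{sec:push}

From now on $\Lambda\subset\Omega$ satisfies (W) and (E). In this part it need not be connected. Upper indices refer to the flow of (W) and lower indices to the isotopy of (E). We set
$$Z_s=\bigcup_{s'\geq s}\pi(\Lambda_{s'}).$$
These sets are closed, $Z_0\setminus Z_s$ is relatively compact, and a given compact set is disjoint from $Z_s$ for $s$ large.

\begin{definition}
We let $\D_s$ be the full subcategory of $\Sh_{\Lambda_s}(N)$ formed by the $F$ such that $\Hom(F,\shl)=0$ for all $\shl\in\Loc(N)$.
\end{definition}

If $a$ is the map from $N$ to a point, the functor $a^!$ takes values in $\Loc(N)$. By adjunction,
\begin{equation}\label{eq:gammac}
\Gamma_c(N;F)=0\qquad\text{for all }F\in\D_s.
\end{equation}

The track of a positive isotopy is immersed, hence embedded for short times. So there are $0=s_0<s_1<\cdots$, tending to infinity, and Hamiltonians $K_i\geq0$ supported in $\Omega$ such that $\varphi_1^{K_i}(\Lambda_{s_{i-1}})=\Lambda_{s_i}$. The support of $K_i$ can be taken as close as we wish to the track over $[s_{i-1},s_i]$. We assume that the family of the $\pi(\supp K_i)$ is locally finite, and we set
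$$\Psi_i=\Phi^{K_i}\circ\cdots\circ\Phi^{K_1}.$$
Any given $s$ can be included among the $s_i$. This has two consequences. First, each $\Lambda_s$ satisfies (W) and (E), since we can transport the contact form. Second, the functors $\Psi_i$ give equivalences
\begin{equation}\label{eq:transport}
\D_0\simeq\D_s
\end{equation}
which preserve simple sheaves and change nothing outside a compact subset of $N$.

\begin{lemma}\label{lem:support}
Let $A=\emptyset$ or $A=S^*N\setminus\Omega$. Let $F\in\Sh_{\Lambda\cup A}(N)$ satisfy $\Hom(F,G)=0$ for all $G\in\Sh_A(N)$. Then $\ms(F)\subset\Lambda$ and $\supp(F)\subset Z_0$. In particular the objects of $\D_s$ are supported in $Z_s$.
\end{lemma}
\begin{proof}
Let $F_\infty=\varinjlim_i\Psi_iF$. Over a relatively compact open set this system is eventually constant, and the front of $\Lambda_{s_i}$ eventually misses the set. Hence $F_\infty\in\Sh_A(N)$. By~\eqref{eq:inert} we have $\Hom(F_\infty,G)\simeq\Hom(F,G)=0$ for $G\in\Sh_A(N)$. Taking $G=F_\infty$ gives $F_\infty=0$.

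Locally on $N$, the morphism $F\to F_\infty$ is a finite composition of continuation morphisms. So it is a microlocal isomorphism along $A$, and $\ms(F)\cap A=\emptyset$. If $x\notin Z_0$, we can choose the $K_i$ with $x\notin\pi(\supp K_i)$ for all $i$. Then $F_x\simeq(F_\infty)_x=0$. The last assertion is the case $A=\emptyset$ applied to $\Lambda_s$.
\end{proof}

\section{Quantization}

\begin{proposition}\label{prop:quant}
For each $s\geq0$ the functor $m\colon\D_s\to\msh(\Lambda_s)$ is an equivalence. For any $x\notin Z_s$ we have
\begin{equation}\label{eq:vanish}
\D_s=\{F\in\Sh_{\Lambda_s}(N);\ F_x=0\}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume $s=0$. We set $A=S^*N\setminus\Omega$. Let $h>0$ be the homogeneous function, defined over $\Omega$, which generates the flow of (W). For $\delta$ small, the Legendrians $\Lambda^t$, $t\geq-\delta$, are defined and pairwise disjoint, and Theorem~\ref{thm:double} applies.

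\medskip\noindent
(i) Let $\chi\geq0$ have compact support in $\Omega$ and be $1$ near $\Lambda^{[-\delta,4\delta]}$. We set $R_t=\Phi^{t\chi h}$ and $P=R_\delta\circ w$. Then $\ms(PE)\subset\Lambda\cup\Lambda^{2\delta}$. By~\eqref{eq:left}, Proposition~\ref{prop:wrap}(i) and the full faithfulness of $w$,
$$\Hom(E',mPE)\simeq\Hom(wE',R_\delta wE)\simeq\Hom(wE',wE)\simeq\Hom(E',E).$$
Thus $mP\simeq\id$. For $G\in\Sh_\Lambda(N)$ the same results give
\begin{equation}\label{eq:P}
\Hom(PE,G)\simeq\Hom(PE,R_\delta G)\simeq\Hom(wE,G)\simeq\Hom(E,mG).
\end{equation}

\medskip\noindent
(ii) The microsupport of $R_{3\delta}wE$ lies in $\Lambda^{2\delta}\cup\Lambda^{4\delta}$, so~\eqref{eq:left} gives $\Hom(wE,R_{3\delta}wE)=0$. In particular the continuation morphism $wE\to R_{3\delta}wE$ is zero. For $G\in\Sh_A(N)$ it induces an isomorphism on $\Hom(\cdot,G)$, by~\eqref{eq:inert}. Therefore
\begin{equation}\label{eq:PA}
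\Hom(PE,G)\simeq\Hom(wE,G)=0\qquad\text{for }G\in\Sh_A(N).
\end{equation}

\medskip\noindent
(iii) Let $Q$ be the composition of $P$ with the left adjoint of the inclusion $\Sh_{\Lambda\cup A}(N)\subset\Sh(N)$. By~\eqref{eq:PA} and Lemma~\ref{lem:support}, $Q$ takes values in $\D_0$. By~\eqref{eq:P} it is left adjoint to $m\colon\Sh_\Lambda(N)\to\msh(\Lambda)$.

We compute $mQ$. Choose an increasing sequence of functions $\chi_i$ with values in $[0,1]$ and compact supports in $\Omega\setminus\Lambda$. We ask that any compact subset of $\Omega\setminus\Lambda$ lie in $\{\chi_i=1\}$ for $i$ large, and that $\chi_i=1$ near $\Lambda^{[2\delta,2\delta+i]}$. This is possible by (W). Proposition~\ref{prop:wrap}(ii) gives
$$QE\simeq\varinjlim_{i\geq0}F_i,\qquad F_i=\Phi^{i\chi_ih}PE,\qquad\ms(F_i)\subset\Lambda\cup\Lambda^{2\delta+i}.$$
The morphisms $mF_i\to mF_{i+1}$ are isomorphisms, because the Hamiltonians vanish near $\Lambda$. By~\eqref{eq:right} the transition maps of the system $\Hom(F_i,wE'[1])$ are isomorphisms too. Using~\eqref{eq:right} twice more, we obtain
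$$\Hom(mQE,E')\simeq\Hom(QE,wE'[1])\simeq\Hom(PE,wE'[1])\simeq\Hom(E,E'),$$
naturally in $E$ and $E'$. Thus $mQ\simeq\id$. For an adjoint pair, any such isomorphism of functors implies that the unit $\id\to mQ$ is invertible. So $Q$ is fully faithful.

\medskip\noindent
(iv) Let $F\in\Sh_\Lambda(N)$ and let $\shl$ be the cone of $QmF\to F$. Then $m\shl=0$, so $\shl$ is a local system. If $F\in\D_0$, then $\Hom(\shl,\shl)=0$ and $\shl=0$. This proves the first assertion. If instead $F_x=0$ for some $x\notin Z_0$, then $\shl_x=0$ by Lemma~\ref{lem:support}. Again $\shl=0$, and $F\in\D_0$. The other inclusion in~\eqref{eq:vanish} is Lemma~\ref{lem:support}.
\end{proof}

\section{Restriction at infinity}

We set $\Hom_\infty(F,G)=\varinjlim_K\Hom(F|_{N\setminus K},G|_{N\setminus K})$, where $K$ runs over the compact subsets of $N$. The fiber of the restriction map $\Hom(F,G)\to\Hom_\infty(F,G)$ is $\Gamma_c(N;\shom(F,G))$.

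\begin{proposition}\label{prop:infinity}
For $F,G\in\D_s$, the restriction map $\Hom(F,G)\to\Hom_\infty(F,G)$ is an isomorphism.
\end{proposition}
\begin{proof}
We may assume $s=0$. Fix $r$ such that $Z_{s_r}\cap\pi(\Lambda)=\emptyset$. With $h$ as in the previous proof, choose $T>0$ such that $rK_i\leq Th$ for $i\leq r$. Let $\chi\geq0$ have compact support in $\Omega$ and be $1$ near $\Lambda^{[0,T]}$ and on the supports of $K_1,\dots,K_r$. We set $H=T\chi h$.

The morphisms $\Phi^{K_i}\to\Phi^{H/r}$ factor the continuation morphism of $H$ as $G\to\Psi_rG\to\Phi^HG$. Both arrows are isomorphisms outside a compact set. So the restriction map factors as
$$\Hom(F,G)\xrightarrow{\ a\ }\Hom(F,\Psi_rG)\xrightarrow{\ b\ }\Hom(F,\Phi^HG)\xrightarrow{\ c\ }\Hom_\infty(F,G).$$
By (W) and Proposition~\ref{prop:wrap}(i), $b\circ a$ is an isomorphism.

The sheaf $\Psi_rG$ belongs to $\D_{s_r}$. It is supported in $Z_{s_r}$, and $F$ is locally constant near this set. Hence $\shom(F,\Psi_rG)$ has its microsupport in $\Lambda_{s_r}$ and its support in $Z_{s_r}\neq N$. By~\eqref{eq:vanish} it belongs to $\D_{s_r}$, and by~\eqref{eq:gammac} its cohomology with compact supports is zero. This says that $c\circ b$ is an isomorphism.

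So $b$ has a left and a right inverse, and $a$, $b$, $c$ are all isomorphisms.
\end{proof}

\part{Topological consequences}

Until Section~\ref{sec:jet} we assume that $\Lambda$ is connected. We parametrize the isotopy of (E) and denote by $\pi_s\colon\Lambda\to N$ the resulting front maps.

\section{Vanishing of the Maslov class}

Each $Z_s$ is connected. For a compact set $K$, it therefore lies in a single component of $N\setminus K$ when $s$ is large. These components define an end $\e$ of $N$, and we call them the neighborhoods of $\e$.

\begin{lemma}\label{lem:end}
Some neighborhood $C\neq N$ of $\e$ is contained in $Z_0\setminus\pi(\Lambda)$. The end $\e$ is isolated.
\end{lemma}
\begin{proof}
Take $\cor=\F_2$. By (b) of Section~\ref{sec:recall} and Proposition~\ref{prop:quant}, there is a nonzero $F\in\D_0$. Let $K$ be a compact submanifold of codimension $0$ containing $\pi(\Lambda)$. Then $N\setminus K$ has finitely many components, and $F$ is locally constant on each of them. Proposition~\ref{prop:infinity} shows that $F$ is nonzero on a component $C$ which is not relatively compact. Thus $C\subset\supp(F)\subset Z_0$. For every $s$ the set $C\setminus Z_s$ is relatively compact. Hence $\e$ is the only end of $N$ lying in $C$.
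\end{proof}

From now on all neighborhoods of $\e$ are taken inside $C$. We set $\Loc(\e)=\varinjlim_U\Loc(U)$, where $U$ runs over these neighborhoods, and we write $F_\e\in\Loc(\e)$ for the germ of $F\in\D_s$. Since $Z_0\setminus C$ is compact, Proposition~\ref{prop:infinity} says that
\begin{equation}\label{eq:germ}
\D_s\to\Loc(\e),\quad F\mapsto F_\e,\quad\text{is fully faithful.}
\end{equation}
By~\eqref{eq:transport}, each $F_\e$ is the germ of a local system defined on the whole of $C$.

We say that $s$ is \emph{large} if $Z_s\subset C$. In this case Lemma~\ref{lem:support} and~\eqref{eq:vanish} show that $\D_s$ is stable under products. They also show that, if $U$ is an open set containing $Z_s$,
\begin{equation}\label{eq:tensor}
F\otimes\shl\in\D_s\qquad\text{for }F\in\D_s,\ \shl\in\Loc(U),
\end{equation}
where the tensor product is extended by zero.

\begin{lemma}\label{lem:unit}
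Let $\cor$ be a field such that $\msh(\Lambda)\neq0$, and let $s$ be large.
\begin{itemize}
\item[(i)] There is $F^0\in\D_s$ with $F^0_\e\simeq\cor$.
\item[(ii)] Every object of $\D_s$ is isomorphic to $F^0\otimes W$ for some $W\in\Loc(C)$.
\item[(iii)] The stalks of $mF^0$ are nonzero and have finite total dimension. If $\msh(\Lambda_s)$ has a simple object, then $F^0$ is simple.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\mathcal I$ be the essential image of~\eqref{eq:germ}. It is stable under cones and retracts. It contains the germ of some nonzero $W\in\Loc(C)$, and by~\eqref{eq:tensor} it contains the germ of $W\otimes\shl$ for every $\shl\in\Loc(C)$.

Set $W^*=\shom(W,\cor_C)$ and complete the evaluation morphism to a triangle
$$W\otimes W^*\to\cor_C\xrightarrow{\ c\ }J\xrightarrow{+1}.$$
Over a contractible open set the evaluation has a section, so $c\in H^0(C;J)$ vanishes there. We can cover $C$ by $n+1$ open sets, each a disjoint union of contractible ones. Hence the cup power $c^{n+1}\colon\cor_C\to J^{\otimes(n+1)}$ is zero, and $\cor_C$ is a retract of its fiber. This fiber is an iterated extension of the local systems $W\otimes W^*\otimes J^{\otimes i}$, $0\leq i\leq n$. Therefore $\cor\in\mathcal I$.

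\medskip\noindent
(ii) If $F_\e$ is the germ of $W\in\Loc(C)$, then $F$ and $F^0\otimes W$ have isomorphic germs. We conclude by~\eqref{eq:germ}.

\medskip\noindent
(iii) Let $V$ be a stalk of $mF^0$. It is nonzero by Proposition~\ref{prop:quant}. Consider the natural morphism $V^*\otimes F^0\to\shom(V_N,F^0)$. The target is a product of shifts of $F^0$, so both sides are in $\D_s$. The morphism is invertible near $\e$, hence invertible by~\eqref{eq:germ}. Applying $m$ and taking stalks, we find that $V^*\otimes V\to\Hom(V,V)$ is an isomorphism. So $\id_V$ has finite rank.

If $E$ is simple, then $E\simeq mF^0\otimes\pi_s^{-1}W$ by (ii) and Proposition~\ref{prop:quant}. This forces $\dim V=1$.
\end{proof}

\begin{proposition}\label{prop:maslov}
The Maslov class of $\Lambda$ is zero. For $\cor=\F_2$ the sheaf $F^0$ is simple.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:unit} over $\F_2$. A nonzero bounded complex is not isomorphic to a nontrivial shift of itself. So the Maslov class of $\Lambda_s$, which is that of $\Lambda$, vanishes by (a) of Section~\ref{sec:recall}. The second assertion follows from (b) and Lemma~\ref{lem:unit}(iii).
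\end{proof}

\section{Cohomology and Stiefel--Whitney classes}

For a local system $\shl$ near $\e$ we set $H^*(\e;\shl)=\varinjlim_UH^*(U;\shl)$. For $s\gg0$ the maps $\pi_s\colon\Lambda\to U$ are homotopic through the isotopy. They define
\begin{equation}\label{eq:pullback}
H^*(\e;\shl)\to H^*(\Lambda;\pi_s^{-1}\shl).
\end{equation}

\begin{lemma}\label{lem:cohomology}
Let $\cor$ be a ring. Suppose that for some $s$ there is a simple $F^0\in\D_s$ with $F^0_\e\simeq\cor$. Then~\eqref{eq:pullback} is an isomorphism for all $\shl$.
\end{lemma}
\begin{proof}
By~\eqref{eq:transport} such an $F^0$ exists for every $s$. Let $\shl\in\Loc(U)$ and choose $s$ with $Z_s\subset U$. By~\eqref{eq:tensor}, \eqref{eq:germ} and Proposition~\ref{prop:quant} we have isomorphisms
\begin{equation}\label{eq:two}
H^*(\e;\shl)\xleftarrow{\ \sim\ }H^*\Hom(F^0,F^0\otimes\shl)\xrightarrow{\ \sim\ }H^*(\Lambda;\pi_s^{-1}\shl).
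\end{equation}
The left arrow factors through $H^*(U';\shl)$, where $U'\subset U$ is a neighborhood on which $F^0\simeq\cor$. So $H^*(U';\shl)\to H^*(\e;\shl)$ is onto.

Now replace $U$ by $U'$ and increase $s$ so that $Z_s\subset U'$. The tensor product with $F^0$ maps $H^*(U';\shl)$ to the middle term of~\eqref{eq:two}. Its compositions with the two arrows are the restriction to $\e$ and $\pi_s^*$. Hence these two maps have the same kernel, and the second is onto because the first is.
\end{proof}

\begin{proposition}\label{prop:sw}
We have $w_i(\Lambda)=\pi^*w_i(N)$ for all $i$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:maslov} and Lemma~\ref{lem:cohomology}, the pullback $H^*(\e;\F_2)\to H^*(\Lambda;\F_2)$ is an isomorphism. In particular $H^{n-1}(\e;\F_2)=\F_2$.

In each neighborhood $U$ choose a closed hypersurface $\Sigma$ bounding a smaller neighborhood. Evaluation on $[\Sigma]$ defines a linear form on $H^{n-1}(\e;\F_2)$. It is nonzero, since a proper line in $U$ going from the frontier of $U$ to $\e$ meets $\Sigma$ an odd number of times. So it is an isomorphism.

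The normal bundle of $\Sigma$ is trivial, so the Wu classes of $\Sigma$ are the restrictions of the Wu classes $v_i$ of the bundle $TN$. It follows that $\mathrm{Sq}^ia=v_ia$ for all $a\in H^{n-1-i}(\e;\F_2)$. Pulling back, we see that the $\pi^*v_i$ are the Wu classes of $\Lambda$. We conclude with Wu's formula $w=\mathrm{Sq}(v)$.
\end{proof}

\section{A canonical quantization}\label{sec:canonical}

We can make any one of the $\Lambda_s$ real analytic by applying to all the data a contact diffeomorphism close to the identity, with compact support in $\Omega$. If $s$ is large, a simple $F\in\D_s$ over $\Z$ is then $\R$-constructible. Indeed it is weakly constructible by~\cite[Thm.~8.4.2]{KS90}, so each stalk is the complex of sections over a small ball. We move this ball generically to the region where $F=0$. By the microlocal Morse lemma the sections change finitely many times, each time with cone a shift of $\Z$. Thus the stalks are perfect.

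\begin{theorem}\label{thm:quant}
Let $\Lambda$ be a closed connected Legendrian satisfying {\rm(W)} and {\rm(E)}. Its fronts converge to an isolated end $\e$, its Maslov class is zero and $w(\Lambda)=\pi^*w(N)$. For any commutative ring $\cor$, microlocalization and restriction to the end are equivalences
$$\msh(\Lambda)\xleftarrow{\ \sim\ }\D_0\xrightarrow{\ \sim\ }\Loc(\e).$$
In particular there is $F\in\D_0$ with an isomorphism $F_\e\simeq\cor$, and this pair is unique up to a unique isomorphism. The sheaf $F$ is simple, $\ms(F)=\Lambda$ and $\supp(F)\subset Z_0$.
\end{theorem}
\begin{proof}
The first assertions are Lemma~\ref{lem:end} and Propositions~\ref{prop:maslov} and~\ref{prop:sw}.

Take $\cor=\Z$ and $s$ large. By (c) of Section~\ref{sec:recall} and Proposition~\ref{prop:quant}, there is a simple $G\in\D_s$. Its germ is that of a local system $W$ on $C$ with perfect stalks. For each prime $p$, the sheaf $G\otimes\F_p$ is simple over $\F_p$, and it lies in $\D_s$ by~\eqref{eq:vanish}. Lemma~\ref{lem:unit} shows that the stalks of $W\otimes\F_p$ have total dimension one. Hence the stalks of $W$ are shifts of $\Z$. Then $F^0=G\otimes W^{-1}$ is simple with germ $\Z$.

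For a general $\cor$ we transport $F^0\otimes\cor$ to $\D_0$ by~\eqref{eq:transport}. This gives $F$. Any $\shl\in\Loc(U)$ is the germ of $F^0\otimes_\Z\shl\in\D_s$ as soon as $Z_s\subset U$, hence the germ of an object of $\D_0$. The remaining assertions follow from Proposition~\ref{prop:quant}, Lemma~\ref{lem:support} and~\eqref{eq:germ}.
\end{proof}

\section{The homotopy type of the end}

\begin{theorem}\label{thm:homotopy}
Let $\Lambda$ be as in Theorem~\ref{thm:quant}. For each neighborhood $U$ of $\e$ there are a smaller neighborhood $U'$ and a map $r\colon U'\to\Lambda$ such that, for $s\gg0$,
\begin{itemize}
\item[(i)] $r\circ\pi_s$ is homotopic to $\id_\Lambda$,
\item[(ii)] $\pi_s\circ r\colon U'\to U$ is homotopic to the inclusion.
\end{itemize}
The projective system of fundamental groups at $\e$ is isomorphic to the constant system $\pi_1(\Lambda)$. If $\e$ has a collar $M\times[0,\infty)$, then $\Lambda\to M$ is a homotopy equivalence.
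\end{theorem}
\begin{proof}
We take $\cor=\Z$, and base points along a ray $s\mapsto\pi_s(y)$.

\medskip\noindent
(a) Let $s$ be large and let $\shl$ be the local system on $\Lambda$ given by the regular representation of $\pi_1(\Lambda)$. The object $mF^0\otimes\shl$ comes from $\D_s$. As in Lemma~\ref{lem:unit}(ii), it is isomorphic to $mF^0\otimes\pi_s^{-1}W$ with $W\in\Loc(C)$. Since $mF^0$ is simple, $\shl\simeq\pi_s^{-1}W$. The regular representation is faithful, so $\pi_1(\Lambda)\to\pi_1(C)$ is injective. The same then holds for every $U\subset C$.

\medskip\noindent
(b) Let $p\colon\widehat U\to U$ be the covering with fundamental group $\pi_1(\Lambda)$. The lift $\Lambda\to\widehat U$ gives a section of $p_!\Z$ over $\Lambda$, whose values are elements of the canonical bases of the stalks. By Lemma~\ref{lem:cohomology} it extends to a smaller neighborhood $U'$. As $U'$ is connected, the extension also takes basis elements as values. So the inclusion of $U'$ lifts to a map $U'\to\widehat U$ which extends the lift of $\Lambda$. In particular the image of $\pi_1(U')$ in $\pi_1(U)$ is $\pi_1(\Lambda)$. With (a), this proves the assertion on fundamental groups.

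\medskip\noindent
(c) Using mapping cylinders, we regard $\Lambda$ as a subspace of $U'$ and of $\widehat U$. The map $\Lambda\to\widehat U$ is an isomorphism on $\pi_1$. So the groups $\pi_q(\widehat U,\Lambda)$, $q\geq2$, are abelian and define local systems on $\widehat U$.

The successive obstructions to deforming $U'\to\widehat U$ into $\Lambda$, relative to $\Lambda$, lie in $H^q(U',\Lambda;\pi_q(\widehat U,\Lambda))$. By Lemma~\ref{lem:cohomology} the inductive limit of these groups over the neighborhoods of $\e$ is zero. Each obstruction therefore dies after shrinking $U'$. The dimension being bounded, finitely many steps suffice. The end of the deformation is the required map $r$.

The neighborhoods given by a collar are all homotopy equivalent to $M$ through the projection, so the last assertion follows from (i) and (ii).
\end{proof}

\section{Collars and Whitehead torsion}

We first recall how constructible sheaves give simple homotopy types; see~\cite{Mi66} for the torsion. Let $\Pi$ be a group. Let $\shl$ be the local system with stalk $\Z[\Pi]$ defined by a principal $\Pi$-covering of a real analytic manifold $X$. For a compactly supported $\R$-constructible sheaf $G$ over $\Z$ we set
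$$\mathcal C(G)=\Gamma(X;G\otimes\shl).$$
Filter by the skeleta of a triangulation adapted to $G$. The graded pieces are finite sums of complexes $G_\sigma\otimes\Z[\Pi][-\dim\sigma]$, with $G_\sigma$ perfect over $\Z$. Since $\mathrm{Wh}(1)=0$, this gives $\mathcal C(G)$ a finite free model, well defined up to simple equivalence. The construction is additive in distinguished triangles and invariant under subdivision. For the constant sheaf on a compact polyhedron it gives the cellular cochains.

Each $G$ is an iterated extension of sheaves supported in arbitrarily small contractible open sets. For these, $\mathcal C(G)$ and its simple type are induced from $\Z$. By additivity, the isomorphisms given by proper subanalytic direct images and by Verdier duality are simple.

We set $\DD G=\shom(G,\Z_X)$. It follows that, if $\mathcal C(G)$ is acyclic with torsion $x\in\mathrm{Wh}(\Pi)$, then $\mathcal C(\DD G)$ is acyclic with a torsion $x^\dagger$ which depends only on $x$. Up to a sign fixed by $\dim X$, the map $x\mapsto x^\dagger$ is the usual involution twisted by the orientation character, which in our case is defined on $\Pi$.

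\begin{theorem}\label{thm:collar}
Let $\Lambda$ be as in Theorem~\ref{thm:quant} and assume $n\geq6$. Then $\e$ has a collar $M\times[0,\infty)$, with $M$ closed, such that $\Lambda\to M$ is a simple homotopy equivalence.
\end{theorem}
\begin{proof}
(i) We set $\Pi=\pi_1(\Lambda)$. By Theorem~\ref{thm:homotopy} the fundamental group is stable at $\e$ and finitely presented. Under these conditions Siebenmann~\cite{S65} proves the following. The end has arbitrarily small closed neighborhoods $Y$ which are connected manifolds with compact connected boundary, with $\pi_1(\partial Y)\simeq\pi_1(Y)\simeq\Pi$. If these $Y$ have the homotopy type of finite complexes, then $\e$ has a collar. By Wall's criterion~\cite{W66}, it is enough to show that the chain complex of the universal cover $\widetilde Y$ is equivalent to a finite complex of finitely generated free $\Z[\Pi]$-modules.

Choose $s$ large with $Z_s\subset\operatorname{Int}Y$, and assume $\Lambda_s$ analytic. Let $F\in\D_s$ be the simple sheaf over $\Z$ with germ $\Z$. Let $U\subset\operatorname{Int}Y$ be a neighborhood of $\e$, with compact analytic boundary, on which $F\simeq\Z$. Let $\shl'$ be the regular local system of $Y$, twisted by the orientation sheaf. By~\eqref{eq:tensor} and~\eqref{eq:gammac} we have $\Gamma_c(N;F\otimes\shl')=0$. The excision triangle gives
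$$\Gamma_c(U;\shl')\simeq\Gamma(N;F_{N\setminus U}\otimes\shl')[-1].$$
The sheaf $F_{N\setminus U}$ is constructible with compact support, so the right hand side has a finite free model. By Poincar\'e duality the left hand side is, up to shift, the chain complex of the preimage of $U$ in $\widetilde Y$. Since $Y$ is obtained from $\overline U$ by attaching finitely many cells, the chains of $\widetilde Y$ have a finite free model too. Hence $\e$ has a collar.

\medskip\noindent
(ii) We identify the interior of this collar with $X=M_0\times\R$, the end being at $+\infty$. We take for $\shl$ the regular local system of $X$. Choose $s$ large with $Z_s\subset X$ and $\Lambda_s$ analytic, and let $F\in\D_s$ be as in (i). Choose $T$ such that $F=0$ near $\{t\leq-T\}$ and $F\simeq\Z$ near $\{t\geq T\}$. We set
$$I=M_0\times[-T,T],\qquad A=(\DD F\otimes F)_I,\qquad B=\shom(F,F)_I.$$
By biduality, $\DD A\simeq\shom(F,F)_{\operatorname{Int}I}$. Since $F$ is simple, Sato's triangle~\cite[\S4.3]{KS90} and the excision triangle read
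\begin{equation}\label{eq:triangles}
A\to B\xrightarrow{\ f\ }(\pi_s)_*\Z_\Lambda\xrightarrow{+1},\qquad
\DD A\to B\xrightarrow{\ g\ }\Z_{M_0\times\{T\}}\xrightarrow{+1}.
\end{equation}
We have $\mathcal C(B)\simeq\Hom(F,F\otimes\shl)$, and $\mathcal C(f)$, $\mathcal C(g)$ are the two isomorphisms~\eqref{eq:two}. So $\mathcal C(A)$ is acyclic. Let $x$ be its torsion. The torsions of $\mathcal C(f)$ and $\mathcal C(g)$, defined as those of their cones, are $-x$ and $-x^\dagger$.

Let $u\colon\Z_I\to B$ be given by $\id_F$. Then $\mathcal C(g\circ u)$ is the restriction from $I$ to $M_0\times\{T\}$, which is simple. Hence $\mathcal C(u)$ has torsion $x^\dagger$. Finally $\mathcal C(f\circ u)$ is the pullback of cochains by $\pi_s\colon\Lambda\to I$. This pullback thus has torsion $x^\dagger-x$.

\medskip\noindent
(iii) Since $\dim M_0\geq5$, all torsions are realized by $h$-cobordisms, and these are invertible~\cite{Mi66}. So we can find an $h$-cobordism $S\subset I$, between a hypersurface $M\subset\operatorname{Int}I$ and $M_0\times\{T\}$, such that $\mathcal C(\Z_{S\setminus M})$ has torsion $x$. We may take $M$ analytic.

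With $A=\Z_{S\setminus M}$ and $B=\Z_S$ we have the triangles~\eqref{eq:triangles} again, $\Lambda$ being replaced by $M$. The computation of (ii) shows that the pullback of cochains by $M\subset I$ also has torsion $x^\dagger-x$. Therefore the composition of $\pi_s\colon\Lambda\to I$ with a homotopy inverse of $M\subset I$ is simple.

It remains to note that $S\cup(M_0\times[T,\infty))$ is diffeomorphic to $M\times[0,\infty)$, because $S$ is invertible. This is the required collar.
\end{proof}

\begin{corollary}\label{cor:iff}
Let $\e$ be an end of a connected manifold $N$ of dimension at least $6$. Then $\e$ has a collar if and only if some closed connected Legendrian of $S^*N$ satisfies {\rm(W)} and {\rm(E)} with fronts converging to $\e$.
\end{corollary}
\begin{proof}
One direction is Theorem~\ref{thm:collar}. Given a collar $M\times[0,\infty)$, choose a metric which is a product on it. The geodesic flow then gives (W) and (E) for the unit conormal bundle of $M\times\{1\}$ pointing towards $\e$.
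\end{proof}

\begin{example}\label{ex:milnor}
The manifolds $M=L(7,1)\times S^4$ and $M'=L(7,2)\times S^4$ are $h$-cobordant, but their Reidemeister torsions show that they are not simple homotopy equivalent~\cite{Mi61,Mi66}. We have $M\times\R\simeq M'\times\R$. By the proof of Corollary~\ref{cor:iff}, $S^*(M\times\R)$ contains a Legendrian diffeomorphic to $M'$ which satisfies (W) and (E). So the collar in Theorem~\ref{thm:collar} cannot be fixed in advance. By~\cite{AK18} this Legendrian is not even diffeomorphic to an exact Lagrangian of $T^*M$.
\end{example}

\section{Reeb chords in jet spaces}\label{sec:jet}

\begin{corollary}\label{cor:jet}
Let $M$ be a connected manifold of positive dimension and $\Lambda\subset J^1M$ a closed Legendrian. Suppose that, for some contact form on $J^1M$, the Reeb trajectories starting on $\Lambda$ exist for all positive times and never return to $\Lambda$. Then:
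\begin{itemize}
\item[(i)] $M$ is closed, $\Lambda$ is connected, its Maslov class is zero, and $\Lambda\to M$ is a homotopy equivalence;
\item[(ii)] for any commutative ring $\cor$ there is a sheaf $F$ on $M\times\R$, unique up to isomorphism, with $\ms(F)=\Lambda$, $F=0$ for $t\ll0$ and $F\simeq\cor$ for $t\gg0$.
\end{itemize}
\end{corollary}
\begin{proof}
We take $N=M\times\R$ and $\Omega=J^1M$. The translations in $t$ give (E).

Suppose first that $\Lambda$ is connected. By Lemma~\ref{lem:end} the set $Z_0$ contains a neighborhood of $\e$, hence a slice $M\times\{t\}$ with $t\gg0$. So $\Lambda\to M$ is onto, $M$ is compact, and $\e$ is the end $t\to+\infty$. By~\eqref{eq:vanish}, $\D_0$ consists of the objects of $\Sh_\Lambda(N)$ which vanish for $t\ll0$. The assertions now follow from Theorems~\ref{thm:quant} and~\ref{thm:homotopy}.

If $\Lambda$ had two components, their canonical sheaves would belong to the category $\D_0$ of $\Lambda$ and would be isomorphic outside a compact set. By Proposition~\ref{prop:infinity} they would be isomorphic. This is impossible, since their microsupports differ.
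\end{proof}

For the standard contact form, Corollary~\ref{cor:jet} is the main theorem of~\cite{G12}. For $M=\R^d$ it says that every closed Legendrian of the standard contact $\R^{2d+1}$ has a chord for every contact form with complete Reeb flow.

\begin{corollary}\label{cor:chord}
Let $N$ be a closed manifold whose universal cover is diffeomorphic to $\R^n$, $n\geq2$, for instance a manifold of nonpositive curvature. Let $\Lambda\subset S^*N$ be a closed connected Legendrian such that $\pi_1(\Lambda)\to\pi_1(N)$ is trivial. Then $\Lambda$ has a Reeb chord for every contact form on $S^*N$.
\end{corollary}
\begin{proof}
The Reeb flow lifts to a complete flow on $S^*\R^n$, and the hodograph transformation identifies $S^*\R^n$ with $J^1S^{n-1}$. The union of two distinct lifts of $\Lambda$ is a closed Legendrian which is not connected. By Corollary~\ref{cor:jet} it has a chord, and this chord projects to a chord of $\Lambda$.
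\end{proof}

\begin{thebibliography}{AACK25}

\bibitem[A12]{A12} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. \textbf{189} (2012).

\bibitem[AACK25]{AACK25} M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem[ACGK20]{ACGK20} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, arXiv:2011.13178.

\bibitem[AK18]{AK18} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. \textbf{220} (2018).

\bibitem[BC26]{BC26} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

\bibitem[CE12]{CE12} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications \textbf{59}, 2012.

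\bibitem[FSS08]{FSS08} K.~Fukaya, P.~Seidel and I.~Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. \textbf{172} (2008).

\bibitem[GPS20]{GPS20} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES \textbf{131} (2020).

\bibitem[G12]{G12} S.~Guillermou, \emph{Quantization of conic Lagrangian submanifolds of cotangent bundles}, arXiv:1212.5818.

\bibitem[G23]{G23} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023).

\bibitem[GKS12]{GKS12} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012).

\bibitem[IK23]{IK23} Y.~Ike and T.~Kuwagaki, \emph{Microlocal categories over Novikov rings}, arXiv:2307.01561.

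\bibitem[J20]{J20} X.~Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.

\bibitem[JT17]{JT17} X.~Jin and D.~Treumann, \emph{Brane structures in microlocal sheaf theory}, arXiv:1704.04291.

\bibitem[KS90]{KS90} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren der Math. Wiss. \textbf{292}, Springer, 1990.

\bibitem[Kr13]{Kr13} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. \textbf{17} (2013).

\bibitem[Ku23]{Ku23} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. \textbf{415} (2023).

\bibitem[KL22]{KL22} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem[Li23]{Li23} W.~Li, \emph{Lagrangian cobordism functor in microlocal sheaf theory II}, arXiv:2308.05089.

\bibitem[Ma16]{Ma16} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016).

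\bibitem[Mi61]{Mi61} J.~Milnor, \emph{Two complexes which are homeomorphic but combinatorially distinct}, Ann. of Math. \textbf{74} (1961).

\bibitem[Mi66]{Mi66} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966).

\bibitem[Mo01]{Mo01} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001).

\bibitem[N09]{N09} D.~Nadler, \emph{Microlocal branes are constructible sheaves}, Selecta Math. \textbf{15} (2009).

\bibitem[NS20]{NS20} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[O26]{O26} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[PS25]{PS25} N.~Porcelli and I.~Smith, \emph{Bordism from quasi-isomorphism}, arXiv:2509.21587.

\bibitem[RS18]{RS18} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. RIMS \textbf{54} (2018).

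\bibitem[S65]{S65} L.~Siebenmann, \emph{The obstruction to finding a boundary for an open manifold of dimension greater than five}, Ph.D. thesis, Princeton, 1965.

\bibitem[W66]{W66} C.~T.~C.~Wall, \emph{Finiteness conditions for CW complexes II}, Proc. Roy. Soc. London Ser. A \textbf{295} (1966).

\end{thebibliography}

\end{document}
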